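\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{corollary}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\W}{\mathbb{W}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\sF}{\mathsf{F}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\sT}{\mathsf{T}}
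\newcommand{\p}{\mathfrak{p}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\gI}{\hat{\mathfrak{g}}\textup{-mod}^I_\kappa}
\newcommand{\mxd}{\operatorname{Rep}^{\mathrm{mxd}}_q(G)}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Par}{Par}
\DeclareMathOperator{\oblv}{oblv}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Ad}{Ad}

\title{The Extended Kazhdan--Lusztig Equivalence\\ at Every Non-critical Level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that Iwahori-integrable representations of an affine Lie algebra and representations of the mixed quantum group form equivalent DG categories at every non-critical level. This removes the lower bound on the order of the root of unity from a theorem of Chen and Fu. At every negative level, our functor also induces an equivalence of abelian categories between the Kazhdan--Lusztig category and representations of Lusztig's quantum group.
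\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{What is Done Here}

Let $G$ be a connected reductive group over $\C$. A level $\kappa$ is \emph{non-critical} if its difference from the critical level is a non-degenerate form. On each simple factor that difference is $c$ times the basic form, for some $c=k+h^\vee\neq0$. We call $\kappa$ \emph{negative} if no $c$ lies in $\Q_{>0}$; thus irrational levels count as negative. A non-critical level determines a quantum parameter $q$.

Kazhdan and Lusztig \cite{KL} compared the following categories at negative level, avoiding certain small roots of unity:
\begin{itemize}
\item $\KL_\kappa(G)^\heartsuit$, the finite length $\hat\g$-modules that are integrable for the arc group;
\item $\Rep_q(G)^\heartsuit$, the finite-dimensional weight modules over Lusztig's quantum group.
\end{itemize}
Gaitsgory \cite{Ga} conjectured an Iwahori version. It relates the renormalized DG category $\gI$ to the category $\mxd$, in which the positive half of the quantum group is Lusztig's and the negative half is its graded dual. Chen and Fu \cite{CF} constructed such an equivalence using factorization algebras. When $c=\pm p/p'$ is rational and in lowest terms, they require $p$ to be at least roughly the Coxeter number; in type $E_8$ the bound is $p\geq29$. We prove that no condition is needed.

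\begin{theorem}[Main Theorem]\label{thm:main}
For every connected reductive $G$ and every non-critical level $\kappa$, there is an equivalence of DG categories
\[\sF_\kappa:\gI\simeq\mxd.\]
If $\kappa$ is negative, it takes the Wakimoto module $\W_\lambda$ to the quantum Verma module $M_\lambda$ for every weight $\lambda$.
\end{theorem}

Since $q$ is undefined at the critical level, this is the whole range of the problem. Chen and Fu also expected, without proof, that their functor restricts to a $t$-exact equivalence of the spherical categories. We prove this for our functor.

\begin{theorem}\label{thm:sph}
For every negative $\kappa$ there is an equivalence of abelian categories
\[\sG:\Rep_q(G)^\heartsuit\simeq\KL_\kappa(G)^\heartsuit\]
that takes Weyl modules to Weyl modules and satisfies $\sF_\kappa\circ\oblv\circ\,\sG\simeq\oblv$.
\end{theorem}

Every root of unity arises from a negative rational level. So Theorem~\ref{thm:sph} has the following immediate consequence.

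\begin{corollary}
In every type and at a root of unity of any order, the decomposition numbers of quantum Weyl modules equal those of affine Weyl modules. In particular, the simple characters of Lusztig's quantum group are given by the Kazhdan--Lusztig type formula of \cite{KT} for $\hat\g$.
\end{corollary}

The closest earlier results are collected in Table~\ref{tbl}.

\begin{table}[h]
\centering
\begin{tabular}{lll}
Source & Roots of unity covered & $\mxd$ is compared with\\ \hline
Chen--Fu \cite{CF} & $p$ at least about $h$ & $\gI$\\
Situ \cite{Si} & odd prime power order $>h$ (principal block) & coherent sheaves\\
Losev \cite{Lo} & odd order, prime to $3$ for $G_2$ & Soergel modules\\
This paper & all & $\gI$
\end{tabular}
\caption{Known ranges}\label{tbl}
\end{table}

We add three comments.
\begin{itemize}
\item Losev imposes no inequality on the order, and he expects his method to adapt to even orders. Levels such as $c=-2,-4,\dots,-28$ in type $E_8$ are covered by none of the earlier results in the table. We also allow the degenerate case where $q(\alpha)=1$ for some root $\alpha$.
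\item The theorem of \cite{KL} excludes small $p$ in types $E_6,E_7,E_8$. For the state of the non-simply-laced case, and announcements of forthcoming work on it, see \cite[\S1.2]{LW}. Theorem~\ref{thm:sph} covers all these cases, but only as a statement about abelian categories.
\item The proof does not use the equivalences of \cite{KL}, \cite{CF} or \cite{Lo}.
\end{itemize}

\subsection{Proof via Deformation}

We deform the highest weight and the level together, over a power series ring $R$ in $\operatorname{rk}G+1$ variables. Each side then has standard objects indexed by weights. Their extensions in codimension one are recorded by the same labelled graph $\cG_c$. Each side also has a Soergel functor, which sends standard objects to free $R$-modules of rank one. We call a category with this structure a \emph{model} of $\cG_c$, and we show that any two models are equivalent.

This strategy descends from Soergel \cite{So}, Andersen--Jantzen--Soergel \cite{AJS} and Fiebig \cite{F1,F2}; see \cite{CDR} for its use in quantum Langlands. Losev \cite{Lo} introduced it for the mixed quantum group. We take three ideas from him: the choice of $R$, Whittaker coinvariants as the quantum Soergel functor, and the comparison of categories through their standardly filtered objects.

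\paragraph{The Quantum Side}
The difficulty is to show that the Soergel functor does not kill maps between Verma modules. This suffices in codimension two. There we prove it by reflecting singular vectors to simple roots, with an argument that makes no reference to the order of $q$.

\paragraph{The Kac-Moody Side}
The difficulty is to show that the whole category is the derived category of Wakimoto-filtered modules. We deduce this from the fact that tilting modules have Wakimoto flags.

\subsection{Technical Aspects}

\begin{enumerate}
\item The uniqueness theorem for models (Section~\ref{s:models}) rests on a reflexivity argument and uses no projective objects.
\item We conjugate by complex powers of Chevalley generators, following Malikov--Feigin--Fuchs \cite{MFF}. The point needed here is that this operation preserves the dual of Lusztig's lattice (Lemma~\ref{lem:grading}).
\item Wakimoto filtrations go back to Arkhipov--Bezrukavnikov \cite{AB}. The associated $t$-structure is studied in \cite{FG,Lo,ADR}. Our treatment uses only Arkhipov's twisting functors, so it applies directly to singular blocks.
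\end{enumerate}

\subsection{Additional Remarks}

We prove nothing about braided monoidal structures or about the Hecke equivariance predicted in \cite{Ga}. We also do not show that our functors are isomorphic to those of \cite{KL} and \cite{CF} where the latter are defined.

Conventions for $q$ in the literature differ by $q\leftrightarrow q^{-1}$. This has no effect on Theorem~\ref{thm:main}, because $\hbar\mapsto-\hbar$ identifies the graphs $\cG_c$ and $\cG_{-c}$ defined below.

\section{Proof Outline}

This section sets up both sides, states three results, and derives Theorem~\ref{thm:main} from them. The three results are proved in Sections~\ref{s:models}--\ref{s:km}.

\subsection{Conventions}

\paragraph{Categories}
Our conventions for DG categories are those of \cite{CF}. We write $\RHom$ for the mapping complex. A perfect complex has \emph{amplitude $\geq0$} if it is represented by finite projective modules in non-negative degrees. A \emph{flag} is a finite filtration with quotients of a specified kind.

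\paragraph{Root Data}
Outside Section~\ref{ss:proof}, $G$ is simple and simply connected. Let $\Lambda\supset Q$ be its weight and root lattices, $\alpha_i$ the simple roots, $W$ the Weyl group, $d$ the lacing number and $\Par$ Kostant's partition function. Long roots satisfy $(\alpha,\alpha)=2$, and this form identifies $\mathfrak t$ with $\mathfrak t^*$. Put $\mathbf e(z)=\exp(\pi\sqrt{-1}\,z)$. The quantum parameter is $q(\lambda)=\mathbf e((\lambda,\lambda)/c)$.

\paragraph{The Base Ring}
Let $R$ be the completed local ring of $\mathfrak t^*\times\C$ at the origin, with coordinates $(x,\hbar)$. Its fraction field is $\K$, and $k(\p)$ is the residue field at a prime $\p$.

\subsection{The Moment Graph and its Models}

\begin{definition}
The graph $\cG_c$ has vertex set $\Lambda$. There is an edge $\mu\to\lambda$ when, for some root $\alpha>0$ and some $m\in\Z$,
\begin{equation}\label{eq:edge}
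\lambda-\mu\in\Z_{>0}\,\alpha,\qquad\Big(\frac{\lambda+\mu}2+\rho,\alpha\Big)+mc=0.
\end{equation}
Its \emph{label} is the prime of $R$ generated by $(x,\alpha)+m\hbar$.
\end{definition}

A label determines $(\alpha,m)$. Hence each vertex meets at most one edge with a given label.

\begin{definition}
A \emph{model} of $\cG_c$ consists of a small $R$-linear stable category $\cD$, objects $\Delta_\lambda$ for $\lambda\in\Lambda$, and an exact $R$-linear functor $\sS:\cD\to\operatorname{Perf}(R)$, subject to the following conditions.
\begin{itemize}
\item[(M1)] $\RHom(\Delta_\mu,\Delta_\lambda)$ is perfect of amplitude $\geq0$, and equals $R$ if $\mu=\lambda$. Moreover $\sS\Delta_\lambda\simeq R$.
\item[(M2)] If $\mu\neq\lambda$ and $\p$ has height one, then $\RHom(\Delta_\mu,\Delta_\lambda)_\p$ is $k(\p)[-1]$ when there is an edge $\mu\to\lambda$ labelled $\p$, and is zero otherwise.
\item[(M3)] If $\p$ has height $\leq2$, the map $H^0(\RHom(\Delta_\mu,\Delta_\lambda)\otimes^Lk(\p))\to k(\p)$ induced by $\sS$ is injective.
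\item[(M4)] Let $\cE\subset\cD$ be the exact category of objects with a $\Delta$-flag. Then $D^b(\cE)\to\cD$ is an equivalence.
\end{itemize}
The \emph{special fiber} of the model is $\Ind(\cD)\otimes_R\C$.
\end{definition}

\begin{theorem}\label{thm:unique}
Any two models of $\cG_c$ are equivalent, by an $R$-linear functor that matches the objects $\Delta_\lambda$.
\end{theorem}

We check (M4) by the usual effaceability criterion \cite[\S12]{Ke}. The functor $D^b(\cE)\to\cD$ is fully faithful if for all $X,Y\in\cE$ there is an admissible monomorphism $Y\to Y'$ in $\cE$ with $\Ext_\cD^{>0}(X,Y')=0$. The dual condition, with an admissible epimorphism $X'\to X$, also suffices.

\subsection{Quantum Groups}\label{ss:qsetup}

Let $U_v$ be the Drinfeld--Jimbo algebra over $\C(v)$, with generators $E_i,F_i,K_i^{\pm1}$ and the pairing $\langle\,,\rangle:U_v^-\times U_v^+\to\C(v)$ of \cite[Ch.~6]{Ja}. Put $\cA=\C[v^{\pm1}]$, $v_\alpha=v^{d(\alpha,\alpha)/2}$ and $v_i=v_{\alpha_i}$. Let $U^+$ be the $\cA$-algebra generated by the divided powers $E_i^{(n)}$, and set
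\[U^-=\{y\in U_v^-:\langle y,U^+\rangle\subset\cA\},\qquad f_i=(v_i-v_i^{-1})F_i\in U^-.\]
Both algebras are $\cA$-free of graded rank $\Par$. The mixed form is the subalgebra $U^-\otimes\cA[K_i^{\pm1}]\otimes U^+$ of $U_v$. This is the definition of \cite{Ga}. The presentation of $U^-$ by Serre relations used in \cite{CF} agrees with it under their hypothesis, but not in general.

Let $S$ be a commutative $\cA$-algebra and $\zeta:Q\to S^\times$ a character. The Verma module $M(\zeta)=U^-_S\mathbf 1$ has $K_i\mathbf 1=v_i^{-1}\zeta(\alpha_i)\mathbf 1$. The coinduced module $M^\vee(\zeta)$ is, as a $U^+$-module, the graded dual of $U^+_S$. For $S=R$ we take
\[v=\mathbf e\Big(\frac1{d(c+\hbar)}\Big),\qquad\zeta_\lambda(\beta)=\mathbf e\Big(\frac{(\lambda+\rho+x,\beta)}{c+\hbar}\Big),\qquad M_\lambda=M(\zeta_\lambda),\quad M^\vee_\lambda=M^\vee(\zeta_\lambda).\]
Let $\cW^q_R$ be the category of $\Lambda$-graded modules over the mixed form in which $K_i$ acts in weight $\lambda$ by $v_i^{-1}\zeta_\lambda(\alpha_i)$. Define $\cW^q_\C$ by setting $x=\hbar=0$.

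We use the following description of $\mxd$ from \cite[\S\S4--5]{Ga}. It is compactly generated by the Verma modules. It has a $t$-structure whose heart consists of the locally $U^+$-nilpotent objects of $\cW^q_\C$. If $P$ is a finite-dimensional graded $U^+$-module and $Y$ is in the heart, then $\Ext$ from the module induced from $P$ to $Y$ equals $\Ext$ of graded $U^+$-modules from $P$ to $Y$.

\begin{proposition}\label{prop:q}
For every $c\neq0$, the stable subcategory of $D(\cW_R^q)$ generated by the $M_\lambda$ is a model of $\cG_c$ with $\Delta_\lambda=M_\lambda$. Its special fiber is $\mxd$.
\end{proposition}

\subsection{Affine Lie Algebra Representations}\label{ss:kmsetup}

Assume $c\notin\Q_{\geq0}$. Let $\hat{\mathfrak h}$ be the affine Cartan subalgebra, including the derivation, and let $\xi$ range over its weights of level $c-h^\vee$. For $\lambda\in\Lambda$, let $\hat\lambda$ be the unique such weight with finite part $\lambda$ and $(\hat\lambda+\hat\rho,\hat\lambda+\hat\rho)=0$. Let $\tau=x+\hbar\Lambda_0$, regarded as an $R$-point of $\hat{\mathfrak h}^*/\C\delta$. Then
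\[(\tau,\alpha+m\delta)=(x,\alpha)+m\hbar.\]

Let $\cW_R$ be the category of $\hat\g\otimes R$-modules graded by the weights $\xi$, in which the Cartan subalgebra of $\hat\g$ acts in degree $\xi$ by $\xi+\tau$. It contains the Verma modules $\M(\xi)$ and their contragredients $\M(\xi)^\vee$, and
\begin{equation}\label{eq:orth}
\RHom(\M(\xi'),\M(\xi)^\vee)=R^{\delta_{\xi\xi'}}.
\end{equation}

We use the standard deformation theory of category $\cO$ \cite[\S2]{F1}. At our levels each $\xi$ has finitely many predecessors in the linkage order. The Serre subcategory attached to a finite order ideal is a highest weight category over $R$ in the sense of \cite[\S4]{Ro}, with standard objects $\M(\xi)$ and costandard objects $\M(\xi)^\vee$. Let $\cO_R$ be the union of these subcategories. Let $\cO_R^\Lambda$ be its direct summand attached to the weights $\hat\lambda$, and let $\cO,\cO^\Lambda$ be the versions over $\C$. We need three formal consequences.
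\begin{itemize}
\item $D^b(\cO_R)$ is generated by the Verma modules, and also by their contragredients. By \eqref{eq:orth} it is a full subcategory of $D(\cW_R)$. Derived contragredient duality $\vee$ preserves it.
\item An object $X$ of $D^b(\cO_R)$ is a module with a dual Verma flag if and only if $\RHom(\M(\xi),X)$ is free and in degree zero for all $\xi$.
\item Every module with a Verma flag embeds in a tilting module, with a cokernel that has a Verma flag \cite[Prop.~4.26]{Ro}.
\end{itemize}
The category $\gI$ is compactly generated by Verma modules and satisfies the analogue of \eqref{eq:orth} \cite[\S1]{Ga}. So forgetting the grading gives an equivalence $\Ind D^b(\cO^\Lambda)\simeq\gI$.

In Section~\ref{ss:wak} we define the Wakimoto module $\W_\lambda\in\cO_R^\Lambda$ as a stable value of twisted Verma modules. This is the usual description; compare \cite[\S4]{Ara} and \cite[\S3]{Ga}.

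\begin{proposition}\label{prop:km}
For every $c\notin\Q_{\geq0}$, the category $D^b(\cO_R^\Lambda)$ is a model of $\cG_c$ with $\Delta_\lambda=\W_\lambda$. Its special fiber is $\gI$.
\end{proposition}

\subsection{Proof of the Main Theorem}\label{ss:proof}

Let $G$ first be simple and simply connected. If $c\notin\Q_{\geq0}$, apply Theorem~\ref{thm:unique} to the models of Propositions~\ref{prop:q} and~\ref{prop:km}, and pass to special fibers.

Let $c\in\Q_{>0}$, and let $\cD$ be the Kac-Moody model of $\cG_{-c}$. By \eqref{eq:edge}, the map $\lambda\mapsto-\lambda-2\rho$ identifies $\cG_c$ with the reverse of $\cG_{-c}$ and preserves labels. Therefore $\cD^{\mathrm{op}}$, with the objects $\W_{-\lambda-2\rho}$ and the functor $\RHom_R(\sS(-),R)$, is a model of $\cG_c$. Its special fiber is the dual of the Iwahori category at $-c$. That dual is the Iwahori category at $c$ \cite[\S1.3]{Ga}. Theorem~\ref{thm:unique} and Proposition~\ref{prop:q} again give the equivalence.

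A general $G$ has a finite central cover $G'$ that is a product of a torus and simple simply connected groups. Both categories for $G'$ are tensor products over these factors. For a torus at a non-degenerate level, both are the category of complexes graded by the weight lattice. Finally, both categories for $G'$ split according to weights modulo roots, and our functor respects this splitting. The categories for $G$ are the summands indexed by the weights of $G$. \qed

The last paragraph also reduces Theorem~\ref{thm:sph} to the simple, simply connected case.

\section{Models of the Moment Graph}\label{s:models}

\subsection{Proof of Theorem \ref{thm:unique}}

Fix a model. Let $\mathcal M$ be the category of finite free $R$-modules $V$ equipped with a $\Lambda$-grading on $V_\K$. Morphisms are the $R$-linear maps that are graded over $\K$. By (M1) and (M2), each $X\in\cE$ splits canonically over $\K$ into isotypic sums of the $\Delta_\lambda$. So $\sS$ lifts to a functor $\cE\to\mathcal M$.

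We show that this functor is fully faithful, and that its image and the exact structure depend only on $\cG_c$. By (M4) this proves the theorem.

\emph{Step 1: a reflexive module.} For $X,Y\in\cE$, let $C$ be the fiber of $\RHom(X,Y)\to\Hom_R(\sS X,\sS Y)$. By (M1) it is represented by finite free modules $C^0\to C^1\to\cdots$. By (M3) and induction on flags, $H^0(C\otimes^Lk(\p))=0$ for $\p$ of height $\leq2$.

Hence $C^0\to C^1$ is injective, and its cokernel $C'$ is free at all primes of height $\leq2$. As $C'$ has projective dimension $\leq1$, it has depth $\geq2$ at all other primes. So $C'$ is reflexive. The module $H^1(C)=\ker(C'\to C^2)$ is then reflexive too. It fits in an exact sequence
\begin{equation}\label{eq:four}
0\to\Hom(X,Y)\to\Hom_R(\sS X,\sS Y)\to H^1(C)\to\Ext^1(X,Y)\to0.
\end{equation}

\emph{Step 2: full faithfulness.} Since $H^1(C)$ is torsion-free, $\Hom(X,Y)$ is saturated in $\Hom_R(\sS X,\sS Y)$. Over $\K$ it consists of the graded maps. Thus $\Hom(X,Y)=\Hom_{\mathcal M}(\sS X,\sS Y)$.

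\emph{Step 3: extensions.} Take $X=\Delta_\mu$, and suppose that $\Delta_\mu$ does not occur in $Y$. Then $\Hom(X,Y)=0$ and $\Ext^1(X,Y)$ is torsion. So \eqref{eq:four} identifies $H^1(C)$ with a reflexive lattice
\[\sS Y\subset L_\mu(Y)\subset(\sS Y)_\K,\qquad L_\mu(Y)/\sS Y=\Ext^1(\Delta_\mu,Y).\]
An element of $H^1(C)$ is an extension together with a splitting of its image under $\sS$. The corresponding $u\in L_\mu(Y)$ is the difference between that splitting and the unique splitting of the extension over $\K$. So the extension has image $\sS Y\oplus R(e+u)$ in $\mathcal M$, where $e$ is a new vector of degree $\mu$.

Let $\p$ have height one. By (M2), $Y_\p$ is a direct sum indexed by the connected components of the subgraph of edges labelled $\p$. Each component has at most two vertices. The summand for the component of $\mu$ is therefore zero or a sum of copies of a single $\Delta_\lambda$. Using (M2) again, we get
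\[L_\mu(Y)_\p=\begin{cases}(\sS Y)_\p+\p^{-1}\big((\sS Y)_\p\cap(\sS Y)_\K^\lambda\big)&\text{if there is an edge $\mu\to\lambda$ labelled $\p$},\\(\sS Y)_\p&\text{otherwise.}\end{cases}\]
A reflexive lattice is the intersection of its localizations at primes of height one. Hence $L_\mu(Y)$ is determined by $\cG_c$ and the object $\sS Y\in\mathcal M$.

\emph{Step 4: the image.} Step 3 and (M1) show that $\Ext^1(\Delta_\mu,\Delta_\lambda)=0$ unless there is an edge $\mu\to\lambda$. Choose a total order $\prec$ on $\Lambda$ refining dominance. Every $X\in\cE$ then has a functorial filtration $X_{\succeq\lambda}$ whose quotients are sums of copies of $\Delta_\lambda$, and
\[\sS(X_{\succeq\lambda})=\sS X\cap\bigoplus_{\nu\succeq\lambda}(\sS X)_\K^\nu.\]
In particular, $X$ is an extension of some $\Delta_\mu^{\oplus m}$ by an object $Y$ in which $\Delta_\mu$ does not occur. By Step 3, the images of such extensions are exactly the lattices $\sS Y\oplus\bigoplus_jR(e_j+u_j)$ with $u_1,\dots,u_m\in L_\mu(Y)$. Induction on the number of weights shows that the image of $\cE$ depends only on $\cG_c$.

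Finally, by the same vanishing of $\Ext^1$, a three-term complex in $\cE$ is a short exact sequence if and only if it is so on each quotient of these filtrations. This condition can be read off in $\mathcal M$. \qed

\subsection{Codimension One}

The next lemma applies on both sides. Work over $S=R_\p$, where $\p$ has height one. Write $M(\xi)$ and $M^\vee(\xi)$ for the Verma and dual Verma modules, and let $C(\xi)$ be the cokernel of the canonical injection $M(\xi)\to M^\vee(\xi)$. The length of each weight space of $C(\xi)$ is the valuation of the corresponding Shapovalov determinant.

\begin{lemma}\label{lem:sub}
Let $\xi'\neq\xi$. If $C(\xi)=0$, then $\RHom(M(\xi'),M(\xi))=0$. Suppose instead that the lengths of the weight spaces of $C(\xi)$ form the character of $M(\xi_1)$, and that $C(\xi_1)=0$. Then $\RHom(M(\xi'),M(\xi))$ is $k(\p)[-1]$ for $\xi'=\xi_1$ and zero otherwise.
\end{lemma}

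\begin{proof}
Orthogonality of Verma and dual Verma modules gives $\RHom(M(\xi'),M(\xi))=\RHom(M(\xi'),C(\xi))[-1]$. In the second case, the simple module of highest weight $\xi_1$ over $k(\p)$ is a subquotient of $C(\xi)$. Since $C(\xi_1)=0$, that simple module is $M^\vee(\xi_1)\otimes k(\p)$. Comparing lengths shows that it is all of $C(\xi)$. Now use orthogonality again.
\end{proof}

\section{The Quantum Model}

\subsection{Verma Modules}

Let $r_i,r_i'$ be the skew derivations of $U_v^+$ from \cite[6.14--6.17]{Ja}. For $u\in U_v^+$ and $y\in U_v^-$ they satisfy
\begin{equation}\label{eq:skew}
uF_i-F_iu=\frac{r_i(u)K_i-K_i^{-1}r'_i(u)}{v_i-v_i^{-1}},\qquad\langle f_iy,u\rangle=-\langle y,r_i'u\rangle,\qquad\langle yf_i,u\rangle=-\langle y,r_iu\rangle.
\end{equation}

\begin{lemma}\label{lem:det}
Up to a unit, the determinant of $M(\zeta)\to M^\vee(\zeta)$ in degree $-\gamma$ is
\[\prod_{\alpha>0}\ \prod_{n>0}\big(\zeta(\alpha)^2-v_\alpha^{2n}\big)^{\Par(\gamma-n\alpha)}.\]
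\end{lemma}

\begin{proof}
It is enough to treat the universal $\zeta$, over $\cA[\zeta(\alpha_i)^{\pm1}]$. By \cite[Prop.~1.9]{DK}, the formula holds up to a monomial in $\zeta$ and a scalar in $\C(v)^\times$. By \eqref{eq:skew}, the matrix entries are Laurent polynomials with lowest monomial $\zeta(\gamma)^{-1}$. Up to a unit, the coefficients of this monomial form the matrix of $\langle\,,\rangle$ on $U^-_{-\gamma}\times U^+_\gamma$. That pairing is perfect. The displayed product also has a unit as its lowest coefficient, so the scalar is a unit of $\cA$.
\end{proof}

For $\zeta=\zeta_\lambda$, the factor indexed by $(\alpha,n)$ is a unit multiple of
\[\mathbf e\Big(\frac{2(\lambda+\rho-n\alpha/2+x,\alpha)}{c+\hbar}\Big)-1.\]
This is invertible unless $(\lambda+\rho-n\alpha/2,\alpha)=-mc$ for some $m\in\Z$. In that case it is a unit multiple of $(x,\alpha)+m\hbar$. So the non-invertible factors correspond exactly to the edges $\lambda-n\alpha\to\lambda$ and generate their labels. Lemma~\ref{lem:sub} gives (M2).

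The complex $\RHom(M_\mu,M_\lambda)$ is the weight $\mu$ part of the normalized bar complex computing $U^+$-cohomology of $M_\lambda$. It is a finite complex of finite free modules in degrees $\geq0$, and it commutes with base change. This gives the first part of (M1).

For (M4), note that a module has a Verma flag if and only if it is graded free of finite rank over $U^-_R$. Given such modules $X,Y$, choose homogeneous generators of $X$, of weights $\mu_j$. Let $P=\bigoplus_j(U_R^+/U^+_{R,>N})\otimes R_{\mu_j}$, where we divide by the elements of height $>N$. For large $N$ the module $X'$ induced from $P$ surjects onto $X$, and the kernel again has a Verma flag. Also $\Ext^{>0}(X',Y)=\Ext_{U^+}^{>0}(P,Y)=0$ for large $N$. Indeed, the higher terms of a free resolution of $P$ are generated in weights too high to occur in $Y$. This proves (M4).

The same argument works over $\C$, both in $D(\cW^q_\C)$ and in $\mxd$. In each of them the Verma modules therefore generate the bounded derived category of modules with a Verma flag. This identifies the special fiber with $\mxd$. It remains to construct $\sS$ and prove (M3).

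\subsection{The Soergel Functor}

For a word $\mathbf i=(i_1,\dots,i_m)$, Feigin's homomorphism (see \cite{Be}) is the graded algebra map
\[\Psi_{\mathbf i}(y)=\sum_{n_1,\dots,n_m\geq0}\epsilon_{n_1,\dots,n_m}\,\big\langle y,E_{i_1}^{(n_1)}\cdots E_{i_m}^{(n_m)}\big\rangle\,\mathsf t_1^{n_1}\cdots\mathsf t_m^{n_m}.\]
Here the $\epsilon$'s are units of $\cA$. The target is the algebra in which $\mathsf t_k$ and $\mathsf t_l$ commute up to $v^{\pm d(\alpha_{i_k},\alpha_{i_l})}$. The map is dual to multiplication from the braided tensor product of the rank one divided power coalgebras to $U^+$. In particular it is defined on $U^-$ over $\cA$.

Let $\Bbbk$ be a field over $\cA$. Monomials in divided powers span $U^+_\Bbbk$, so any two nonzero elements of $U^-_\Bbbk$ have nonzero images under a suitable $\Psi_{\mathbf i}$. Hence \emph{$U^-_\Bbbk$ is a domain}.

Now fix a word that contains each index once, and invert the variables. We obtain a map $\Psi:U^-\to\cP$ to a quantum torus whose graded component of each degree $\gamma\in Q$ is free of rank one. Up to a twist, this is Sevostyanov's Whittaker character \cite{Se}. Define
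\[\sS(X)=\bigoplus_{\lambda_0}\big(\cP\otimes^L_{U^-}X\big)_{\lambda_0},\]
where $\lambda_0$ runs over a set of representatives of $\Lambda/Q$. Then $\sS M_\lambda\simeq R$, which completes (M1).

A map of Verma modules is given by a singular vector $y\mathbf 1$, that is, a homogeneous vector killed by all $E_i^{(n)}$ with $n>0$. The functor $\sS$ turns the map into multiplication by $\Psi(y)$. So (M3) says that $\Psi$ kills no nonzero singular vector over the relevant residue fields.

\subsection{Reflection of Singular Vectors}

Fix $i$ and write $f=f_i$. The Serre relations show that the powers of $f$ form an Ore set in $U_v^-$. Put
\[B=\bigcup_{N\geq0}U^-f^{-N}\subset U_v^-[f^{-1}].\]
Right multiplication by $f$ is injective on $U^-_\Bbbk$ for every field $\Bbbk$. So each $U^-f^{-N}/U^-$ is free over $\cA$.

\begin{lemma}\label{lem:grading}
$B$ is a subalgebra, and $B=\bigoplus_{k\in\Z}B_k$, where $\Ad f$ acts on $B_k$ by $v_i^k$.
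\end{lemma}

\begin{proof}
Let $\ell$ and $\ell'$ be left and right multiplication by $f$. With $a=\langle\alpha_j,\alpha_i^\vee\rangle$, the Serre relation reads
\[\prod_{s=0}^{-a}(\ell-v_i^{a+2s}\ell')F_j=0.\]
So $\Ad f$ is diagonalizable over $\C(v)$ on the localized algebra. On elements of degree $-\gamma$ its eigenvalues are $v_i^k$ with $k\equiv g\pmod2$, where $g=\langle\gamma,\alpha_i^\vee\rangle$. Thus $y\in U^-_{-\gamma}$ can be written as $y_0+\dots+y_N$, where $y_t$ has eigenvalue $v_i^{e+2t}$ and $e=g+2b$ for some $b\in\Z$. We must show that each $y_t$ lies in $B$.

Consider the lowest weight Verma module for Lusztig's form whose generator has $K_i$-eigenvalue $v_i^b$. As an $\cA$-module it is $U^+$, and it is stable under every $F_i^{(j)}$. The transpose of $F_i^{(j)}$ therefore preserves $U^-$. By \eqref{eq:skew}, the transpose of $F_i$ acts in degree $-\gamma$ as a unit times $(\ell-v_i^e\ell')/(v_i-v_i^{-1})$. Each application increases $g$, and hence $e$, by $2$. It follows that
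\[\frac{\prod_{s=0}^{j-1}(\ell-v_i^{e+2s}\ell')}{\prod_{s=1}^j(v_i^{2s}-1)}\,y\in U^-.\]
Multiplying on the right by $f^{-j}$ gives
\[\sum_{t\geq j}\binom tj_{v_i^2}\,y_t\in B\qquad(0\leq j\leq N),\]
where the coefficients are Gaussian binomials. This system is unitriangular, so all $y_t$ lie in $B$. In particular $B$ is stable under $\Ad f^{\pm1}$, and so it is a subalgebra.
\end{proof}

For a unit $z$ of an $\cA$-algebra $S$, let $\phi_z$ be the automorphism of $B_S$ that acts by $z^k$ on $B_k$. Then $\phi_{v_i^a}=\Ad f^a$ for $a\in\Z$. The map $\Psi$ extends to $B$. In a given degree it kills all but one of the $B_k$, because $\cP$ has rank one in that degree. Therefore
\begin{equation}\label{eq:psi}
\Psi(\phi_zy)\text{ is a unit multiple of }\Psi(y)\quad\text{for homogeneous }y\in B_S.
\end{equation}

Call a root $\alpha$ \emph{integral} for $\zeta:Q\to\Bbbk^\times$ if $\zeta(\alpha)^2\in v_\alpha^{2\Z}$.

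\begin{lemma}\label{lem:reflect}
Suppose that $\alpha_i$ is not integral for $\zeta$, and let $y\mathbf 1\in M(\zeta)$ be a nonzero singular vector of degree $-\gamma$. Put $g=\langle\gamma,\alpha_i^\vee\rangle$ and
\[\sigma(y)=f^{-g}\phi_{\zeta(\alpha_i)}(y).\]
Then $\sigma(y)$ lies in $U^-_\Bbbk$ and gives a nonzero singular vector of degree $-s_i\gamma$ in $M(\zeta\circ s_i)$. Moreover, $\Psi(\sigma(y))\neq0$ if and only if $\Psi(y)\neq0$.
\end{lemma}

\begin{proof}
The degree and the non-vanishing are clear, and the last claim follows from \eqref{eq:psi}. For the rest we use the universal ring
\[S=\cA[z_1^{\pm1},\dots,z_r^{\pm1}]\big[(z_i^2-v_i^{2m})^{-1}:m\in\Z\big],\qquad\zeta(\alpha_j)=z_j.\]
Over any $S$-algebra, let $M^{(i)}\subset M(\zeta)$ consist of the vectors killed by all $E_i^{(n)}$, $n>0$. For a weight vector $w\in M^{(i)}$ we have
\[E_i^{(n)}f^nw=\prod_{s=0}^{n-1}(K_iv_i^{-s}-K_i^{-1}v_i^s)\,w,\]
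which is a unit multiple of $w$. Induction on the largest $n$ for which $E_i^{(n)}$ does not kill a given vector shows that $M(\zeta)=\bigoplus_nf^nM^{(i)}$. Consequently $M^{(i)}$ commutes with base change.

It now suffices to prove the following two claims over $S$, for $y\mathbf 1\in M^{(i)}$ of degree $-\gamma$. We write $\mathbf 1'$ for the generator of $M(\zeta\circ s_i)$.
\begin{enumerate}
\item[(a)] $\sigma(y)\in U^-_S$ and $E_i\sigma(y)\mathbf 1'=0$. (As $S$ is flat over $\cA$, all the $E_i^{(n)}$ then kill this vector.)
\item[(b)] If $j\neq i$ and $E_j^{(n)}y\mathbf 1=y'\mathbf 1$, then $E_j^{(n)}\sigma(y)\mathbf 1'=f^{-g}\phi_{z_i}(y')\mathbf 1'$.
\end{enumerate}
Both claims are identities in free $S$-modules and involve finitely many denominators. So we may check them at $z_i=v_i^a$ for all large integers $a$, over the field $\C(v,z_j:j\neq i)$.

At such a point $M(\zeta\circ s_i)$ embeds in $M(\zeta)$ by $\mathbf 1'=f^a\mathbf 1$, and $\sigma(y)f^a=f^{a-g}y$. The vector $y\mathbf 1$ is killed by $E_i$ and has $K_i$-eigenvalue $v_i^{a-g-1}$. Hence $f^{a-g}y\mathbf 1$ is killed by $E_i$. It vanishes in $M(\zeta)/U^-f^a\mathbf 1$, because that quotient is integrable for the $i$-th copy of $U_v(\mathfrak{sl}_2)$. This proves (a). Claim (b) holds because $E_j$ commutes with $f$.
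\end{proof}

\subsection{Faithfulness in Codimension Two}

\begin{proposition}\label{prop:faith}
Let $\Bbbk$ be a field over $\cA$ and $\zeta:Q\to\Bbbk^\times$ a character. Assume either that at most one positive root is integral for $\zeta$, or that $v$ is not a root of unity in $\Bbbk$. Then $\Psi(y)\neq0$ for every nonzero singular vector $y\mathbf 1\in M(\zeta)$.
\end{proposition}

\begin{proof}
\emph{First case.} Suppose that no positive root other than $\alpha$ is integral. Let $y$ have degree $-\gamma$. If $w\in W$ satisfies $w\alpha>0$, then no inversion of $w$ is integral. So Lemma~\ref{lem:reflect} applies at each step of a reduced word for $w$. It produces a nonzero singular vector of degree $-w\gamma$, and hence $w\gamma\geq0$.

Thus every linear form that is positive on $\alpha$ is non-negative on $\gamma$. This forces $\gamma=n\alpha$ with $n\geq0$. Choose $w$ with $w\alpha=\alpha_i$ simple. The reflected vector is a nonzero multiple of $f_i^n$, which $\Psi$ does not kill. By Lemma~\ref{lem:reflect}, $\Psi(y)\neq0$.

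\emph{Second case.} We first show that if $M(\zeta)$ is not simple, then it has a singular vector $y_1\mathbf 1$ of nonzero degree with $\Psi(y_1)\neq0$. By Lemma~\ref{lem:det}, $\zeta(\alpha)^2=v_\alpha^{2n}$ for some $\alpha>0$ and $n>0$. We induct on the height of $\alpha$, for all $\zeta$ at once. If $\alpha=\alpha_i$, take $y_1=f_i^n$. Otherwise choose $i$ with $(\alpha,\alpha_i)>0$, so that $s_i\alpha$ is a positive root of smaller height. There are three possibilities.
\begin{itemize}
\item The root $\alpha_i$ is not integral. Apply the induction hypothesis to $(\zeta\circ s_i,s_i\alpha)$, and then Lemma~\ref{lem:reflect}.
\item We have $\zeta(\alpha_i)^2=v_i^{2a}$ with $a>0$. Take $y_1=f_i^a$.
\item We have $\zeta(\alpha_i)^2=v_i^{2a}$ with $a\leq0$. Then $\zeta(s_i\alpha)^2=v_\alpha^{2n'}$ with $n'=n-a\langle\alpha_i,\alpha^\vee\rangle>0$. Apply the induction hypothesis to $(\zeta,s_i\alpha)$.
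\end{itemize}

Verma modules have finite length when $v$ is not a root of unity. Iterating, we find a simple submodule $U_\Bbbk^-y_0\mathbf 1\subset M(\zeta)$ with $\Psi(y_0)\neq0$. The algebra $U^-_\Bbbk$ is a domain of polynomial growth, so any two nonzero left ideals meet. The submodule $U^-_\Bbbk y\mathbf 1$ therefore contains $y_0\mathbf 1$. Writing $y_0=uy$, we get $\Psi(y)\neq0$.
\end{proof}

\begin{proof}[End of the proof of Proposition \ref{prop:q}]
Let $\p$ have height $\leq2$. If $\hbar\notin\p$, then $v$ is not a root of unity in $k(\p)$. If $\hbar\in\p$, then every root $\alpha$ that is integral for $\zeta_\lambda$ over $k(\p)$ satisfies $(x,\alpha)\in\p$. Two such positive roots would give $\p$ height at least $3$. In both cases Proposition~\ref{prop:faith} applies, and (M3) follows.
\end{proof}

\section{The Kac-Moody Model}\label{s:km}

Throughout this section $c\notin\Q_{\geq0}$.

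\subsection{Twisting Functors}

The functors below are due to Arkhipov \cite{Ark}; see also \cite{AS,Ara}. We prove the properties we need over $R$.

Let $\alpha_i$ be an affine simple root, with Chevalley generators $e,f$. Write $X_f$ for the Ore localization of $X$ at $f$. Define $\sT_iX$ to be $\operatorname{Cone}(X\to X_f)$, with action and grading twisted by the Tits lift $\dot s_i$. This $R$-linear functor replaces $\tau$ by $s_i\tau$. We therefore let $\tau$ vary in its orbit under the affine Weyl group, and omit it from the notation. If $w=s_{i_l}\cdots s_{i_1}$ is a reduced word, put $\sT_w=\sT_{i_l}\cdots\sT_{i_1}$. We will not need independence of the word.

Let $\cD^-\subset D^b(\cO_R)$ consist of the $X$ such that $\RHom(\M(\xi),X)$ lies in degrees $\leq0$ for all $\xi$. It contains all modules with a dual Verma flag.

\begin{lemma}\label{lem:twist}
Put $a=\langle\xi+\hat\rho,\alpha_i^\vee\rangle$ and $h=\langle\tau,\alpha_i^\vee\rangle$.
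\begin{enumerate}
\item[(a)] If $a\notin\Z_{<0}$, then $\sT_i\M(\xi)\simeq\M(s_i\cdot\xi)$. If $a\in\Z_{<0}$, there is an exact sequence
\[0\to\M(s_i\cdot\xi)\to\sT_i\M(\xi)\to\M(\xi)/h\to0.\]
\item[(b)] $\sT_i$ is an equivalence on $D^b(\cO_R)$, with inverse $\vee\circ\sT_i\circ\vee$.
\item[(c)] $\sT_i$ preserves $\cD^-$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The functor $\sT_i$ commutes with induction from the $i$-th minimal parabolic, so this is a computation for $\mathfrak{sl}_2$. Before twisting, the module has basis $u_j=f^{-j}\mathbf 1$ for $j\geq1$, and $eu_j=-j(a+h+j)u_{j+1}$. The vector $u_1$ generates a Verma module for the twisted action. This is everything unless $a=-n\in\Z_{<0}$. In that case it is spanned by $u_1,\dots,u_n,hu_{n+1},hu_{n+2},\dots$, which gives the stated quotient.

(b) By (a), $\sT_i$ preserves $D^b(\cO_R)$, and the stable subcategory generated by its image contains every Verma module. We check full faithfulness. Let $X'$ be the fiber of $X\to X_f$, and similarly for $Y$. Then $\RHom(X',Y_f)=0$, since $X'_f=0$. We also have $\RHom(X_f,Y)=0$. Indeed, we may take $Y=\M(\xi)^\vee$. The complex is then dual to a weight space of the $\hat\n^-$-homology of $X_f$. That homology vanishes, because $U(\hat\n^-)_f$ is flat over $U(\hat\n^-)$ and $\C\otimes_{U(\hat\n^-)}U(\hat\n^-)_f=0$. Hence
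\[\RHom(X',Y')=\RHom(X',Y)=\RHom(X,Y).\]

To find the inverse, let $\omega$ be the Chevalley anti-involution. Then $\RHom(X,Y^\vee)$ is dual to the derived tensor product $Y\otimes^LX$ of weight modules, where $Y$ is a right module via $\omega$. The anti-automorphism $\omega\dot s_i$ sends $f$ to $-f$, so it extends to the localized enveloping algebra. It identifies $Y\otimes^L\sT_iX$ with $\sT_iY\otimes^LX$. (Different Tits lifts give isomorphic functors.) Thus $\vee\circ\sT_i\circ\vee$ is right adjoint to $\sT_i$.

(c) Let $X\in\cD^-$. By (a) and (b), we need only test $\sT_iX$ against $\M(s_i\cdot\xi)$ with $a\in\Z_{<0}$. Here $\M(\xi)\simeq\sT_i\M(s_i\cdot\xi)$, so $\RHom(\M(\xi)/h,\sT_iX)$ lies in degrees $\leq1$. Also $\RHom(\sT_i\M(\xi),\sT_iX)$ lies in degrees $\leq0$. The sequence in (a) gives the claim.
\end{proof}

Let $\n_w\subset\hat\n^-$ be spanned by the root spaces for $-\beta$, where $\beta>0$ and $w\beta<0$. Below, ``free'' means free on a homogeneous basis.

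\begin{lemma}\label{lem:free}
Let $w=w'u$ with $\ell(w)=\ell(w')+\ell(u)$. If a module $N$ is free over $U(\n_w)\otimes R$, then $\sT_uN$ is a module, and it is free over $U(\n_{w'})\otimes R$. The same holds over $\C$.
\end{lemma}

\begin{proof}
By induction we may take $u=s_i$. Then $\n_w=s_i\n_{w'}\rtimes\C f$. So $f$ acts injectively on $N$. By the PBW theorem, $U(\n_w)_f/U(\n_w)=U(s_i\n_{w'})\otimes(\C[f^{\pm1}]/\C[f])$, and the claim follows.
\end{proof}

In particular, the twisted Verma module $\M^w(\xi)=\sT_w\M(w^{-1}\cdot\xi)$ is an $R$-free module. Over $\K$ it is $\M(\xi)$, so it has the character of $\M(\xi)$.

We also record the Kac--Kazhdan determinant formula \cite{KK}. Let $N(\xi)$ be the finite set of positive real roots $\beta$ with $\langle\xi+\hat\rho,\beta^\vee\rangle\in\Z_{>0}$. Since $c\neq0$, the imaginary roots contribute only units. The formula then says that the cokernel of $\M(\xi)\to\M(\xi)^\vee$ is supported, in height one, on the primes generated by $(\tau,\beta)$ for $\beta\in N(\xi)$. These primes are distinct. At the prime attached to $\beta$, the lengths of the weight spaces form the character of $\M(s_\beta\cdot\xi)$.

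\subsection{Wakimoto Modules}\label{ss:wak}

Call $\lambda\in\Lambda$ \emph{good} if $c$ is irrational or if $\lambda+\rho$ is dominant. If $c$ is rational, choose a strictly dominant $\nu$ in the coroot lattice such that $\eta=-c\nu$ lies in $Q$. If $c$ is irrational, put $\nu=\eta=0$. Let $t$ be the translation by $\nu$. It acts by
\[t(\alpha+m\delta)=\alpha+(m-(\alpha,\nu))\delta,\qquad t\cdot\widehat{\lambda+\eta}=\hat\lambda.\]
Put $\sT=\sT_t$. Since $\ell(t^n)=n\ell(t)$, we may take $\sT_{t^n}=\sT^n$. Using the reversed word for $t^{-n}$, we have $\sT^{-n}=\vee\circ\sT_{t^{-n}}\circ\vee$.

The inversions of $t$ are the roots $\beta=\alpha+m\delta$ with $\alpha>0$ and $0\leq m<(\alpha,\nu)$. For such $\beta$ and good $\lambda$,
\[\big(\widehat{\lambda+\eta}+\hat\rho,\beta\big)=(\lambda+\rho,\alpha)+c\,(m-(\alpha,\nu))>0.\]
So Lemma~\ref{lem:twist}(a) gives $\sT\M(\widehat{\lambda+\eta})\simeq\M(\hat\lambda)$ for good $\lambda$.

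\begin{definition}
The \emph{Wakimoto module} is $\W_\lambda=\sT^n\M(\widehat{\lambda+n\eta})=\M^{t^n}(\hat\lambda)$, for any $n\geq0$ such that $\lambda+n\eta$ is good.
\end{definition}

This does not depend on $n$. We have $\W_\lambda=\M(\hat\lambda)$ for good $\lambda$, and $\sT^{-1}\W_\lambda=\W_{\lambda+\eta}$ for all $\lambda$.

Since $\sT$ is an equivalence, the first part of (M1) follows from the same statement for Verma modules. We next check (M2).

Suppose first that $\lambda\neq\mu$ are good. By the determinant formula and Lemma~\ref{lem:sub}, $\RHom(\M(\hat\mu),\M(\hat\lambda))_\p$ is $k(\p)[-1]$ when $\hat\mu=s_\beta\cdot\hat\lambda$ for some $\beta\in N(\hat\lambda)$ and $\p$ is generated by $(\tau,\beta)$. It is zero otherwise. Write $\beta=\alpha+m\delta$. The condition on $\hat\mu$ is then exactly \eqref{eq:edge}, with the requirement $\alpha>0$ replaced by $\beta>0$.

These two requirements agree. If $c$ is irrational, \eqref{eq:edge} forces $m=0$. If $c<0$ is rational, \eqref{eq:edge} and goodness give $m\geq0$ for $\alpha>0$ and $m\leq0$ for $\alpha<0$.

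In general, shift $\lambda$ and $\mu$ by $n\eta$. This replaces $m$ by $m+n(\alpha,\nu)$ in \eqref{eq:edge}, while $\sT^{-n}$ replaces $\tau$ by $t^{-n}\tau$. The label is unchanged, because
\[\big(t^{-n}\tau,\ \alpha+(m+n(\alpha,\nu))\delta\big)=(\tau,\alpha+m\delta).\]
This proves (M2).

\subsection{The Soergel Functor}

The algebra $U(\hat\n^-)$ is a domain of subexponential growth, so it is an Ore domain. Hence the rank over $U(\hat\n^-)$ is additive on $\cO$. A simple module has rank one if it is a Verma module, and rank zero otherwise.

Following \cite{F1}, put
\[\sS=\bigoplus_\xi\ \varinjlim_\Gamma\ \Hom(P^\Gamma(\xi),-).\]
Here $\xi$ runs over the weights whose Verma module over $\C$ is simple, $\Gamma$ runs through an exhausting chain of finite order ideals in the block of $\xi$, and $P^\Gamma(\xi)$ is the projective cover in the corresponding subcategory of $\cO_R$. The functor $\sS$ is exact and sends $R$-free modules to free modules. For $N\in\cO$ we have $\dim\sS N=\operatorname{rank}N$. As $\W_\lambda$ has the character of a Verma module, $\sS\W_\lambda\simeq R$. This completes (M1).

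\begin{lemma}
Over $\C$, the functor $\sS$ kills no nonzero map $\W_\mu\to\W_\lambda$.
\end{lemma}

\begin{proof}
The map is $\sT^n$ of a nonzero map between Verma modules. Such a map is injective with cokernel of rank zero. So it suffices to show that $\sT_i$ preserves the kernel of $\sS$ on $D^b(\cO)$. This kernel is generated by the simple modules $L$ of rank zero.

The functor $\sT_i$ preserves the Euler characteristic of $\sS$, since it does so on Verma modules. The $f$-torsion of $L$ is a submodule, so it is $0$ or $L$. Hence $\sT_iL$ has a single cohomology module, and that module must have rank zero.
\end{proof}

This is the condition of (M3) at the maximal ideal. In the notation of Section~\ref{s:models}, it says that $C^0\to C^1$ is split injective. So the condition holds at every prime.

\subsection{Tilting Modules}

Let $\cE\subset\cO_R^\Lambda$ be the category of modules with a Wakimoto flag. A module lies in $\cE$ if and only if, for large $n$, its image under $\sT^{-n}$ has a Verma flag with good weights.

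\begin{proposition}\label{prop:tilt}
Every tilting module $\Theta\in\cO_R^\Lambda$ lies in $\cE$. If $0\to Y\to\Theta\to Z\to0$ is exact, $Y\in\cE$, and $Z$ has a Verma flag, then $Z\in\cE$.
\end{proposition}

\begin{proof}
The module $\Theta^\vee$ has both a Verma flag and a dual Verma flag. The first shows, by Lemma~\ref{lem:free}, that $\sT_{t^{-n}}\Theta^\vee$ is an $R$-free module. The second shows, by Lemma~\ref{lem:twist}(c), that it lies in $\cD^-$. So $\RHom(\M(\xi),\sT_{t^{-n}}\Theta^\vee)$ has amplitude $\geq0$ and no cohomology in positive degrees. It is therefore free and in degree zero.

Thus $\sT_{t^{-n}}\Theta^\vee$ has a dual Verma flag, and $\sT^{-n}\Theta$ has a Verma flag. Passing to $\K$, we see that the weights of this flag are those of $\Theta$ shifted by $n\eta$. They are good for large $n$, so $\Theta\in\cE$.

Similarly, $\sT_{t^{-n}}Z^\vee$ lies in $\cD^-$. It is the fiber of $(\sT^{-n}\Theta)^\vee\to(\sT^{-n}Y)^\vee$, and for large $n$ both terms have dual Verma flags. So $\RHom(\M(\xi),\sT_{t^{-n}}Z^\vee)$ has amplitude $\geq0$, and we conclude as before.
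\end{proof}

\begin{proof}[End of the proof of Proposition \ref{prop:km}]
Tilting modules generate $D^b(\cO_R^\Lambda)$, so $\cE$ does too. Let $X,Y\in\cE$. To check the effaceability criterion we may apply $\sT^{-n}$, and so assume that $X$ and $Y$ have Verma flags. Embed $Y$ in a tilting module $\Theta$ so that the cokernel has a Verma flag. By Proposition~\ref{prop:tilt} this is an admissible monomorphism in $\cE$, and $\Ext^{>0}(X,\Theta)=0$ by \eqref{eq:orth}. This proves (M4).

Finally, $\RHom$ between Verma modules commutes with base change. So the special fiber is $\Ind D^b(\cO^\Lambda)\simeq\gI$.
\end{proof}

\section{The Spherical Equivalence}

We now prove Theorem~\ref{thm:sph}. Let $c\notin\Q_{\geq0}$ and $\sF=\sF_\kappa$. Modules are over $\C$ unless stated otherwise.

\subsection{Weyl Modules}

The category $\KL_\kappa(G)^\heartsuit$ is the Serre subcategory of $\cO^\Lambda$ generated by the simple modules $L(\hat\lambda)$ with $\lambda$ dominant. It is a highest weight category, with standard objects the Weyl modules $\V^\lambda$ and costandard objects their contragredients.

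The following facts hold for every value of $v$; see \cite[Chs.~14, 29]{Lu} and \cite{Do}.
\begin{itemize}
\item $\Rep_q(G)^\heartsuit$ is a highest weight category. Its standard objects $V_q^\lambda$ and costandard objects $H_q^\lambda$ have Weyl's character $\chi_\lambda$, and $V^\lambda_q$ is the universal finite-dimensional module of highest weight $\lambda$.
\item The right ideal $J_\lambda\subset U^+_\C$ generated by the $E_i^{(n)}$ with $n>\langle\lambda,\alpha_i^\vee\rangle$ has codimension $\dim V_q^\lambda$.
\end{itemize}
By orthogonality of the PBW bases \cite[Ch.~8]{Ja}, $U^-$ is contained in the negative half of Lusztig's form. This gives the functor $\oblv:\Rep_q(G)^\heartsuit\to\mxd^\heartsuit$. It is fully faithful. Indeed, a weight zero vector of $X^*\otimes Y$ killed by all $E_i^{(n)}$ generates a quotient of the trivial module $V_q^0$.

\begin{lemma}\label{lem:nondom}
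If $\mu$ is not dominant, then $\Hom(\W_\mu,X)=0$ for all $X\in\KL_\kappa(G)^\heartsuit$.
\end{lemma}

\begin{proof}
For irrational $c$ the module $\W_\mu$ is a Verma module, and the claim is clear. Let $c$ be rational, and work over $R$.

We first describe $\M^w(\xi)$ at a prime $\p$ of height one. We claim that it is $\M(\xi)^\vee$ if $\p$ is generated by $(\tau,\beta)$ for some $\beta\in N(\xi)$ with $w^{-1}\beta<0$, and that it is $\M(\xi)$ otherwise. Argue by induction, writing $w=s_iw'$ with $\ell(w)>\ell(w')$, so that $\M^w(\xi)=\sT_i\M^{w'}(s_i\cdot\xi)$.

If $(\tau,\alpha_i)\notin\p$, then by Lemma~\ref{lem:twist}(a),(b) the functor $\sT_i$ sends Verma modules to Verma modules and dual Verma modules to dual Verma modules at $\p$. The claim follows. If $(\tau,\alpha_i)\in\p$, then $\M^{w'}(s_i\cdot\xi)_\p$ is the Verma module, because $w'^{-1}\alpha_i>0$. When $\alpha_i\notin N(\xi)$, it is sent to $\M(\xi)_\p$. When $\alpha_i\in N(\xi)$, it equals its contragredient by the determinant formula, and it is sent to $\M(\xi)^\vee_\p$. This proves the claim.

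The module $\M^w(\xi)$ and its contragredient are free lattices in the simple module $\M(\xi)_\K$. After normalizing the highest weight line, they are determined by these localizations. By the claim, $\W_\mu^\vee$ is of dual Verma type exactly at the roots $\alpha+m\delta\in N(\hat\mu)$ with $\alpha>0$.

Choose a finite simple root $\alpha_i$ with $(\mu+\rho,\alpha_i)\leq0$. As $c<0$, no root $\alpha_i+m\delta$ lies in $N(\hat\mu)$. Choose a dominant $\nu'$ in the coroot lattice that is orthogonal to $\alpha_i$ and to no other simple root. Let $u$ be the translation by $-n\nu'$, with $n$ large. Then $\M^u(\hat\mu)$ is of dual Verma type exactly at the roots $\alpha+m\delta\in N(\hat\mu)$ with $\alpha>0$ and $\alpha\neq\alpha_i$. Therefore $\W_\mu^\vee\simeq\M^u(\hat\mu)$.

Since $u^{-1}\alpha_i>0$, Lemma~\ref{lem:free} shows that this module is free over $R[f_i]$. So $f_i$ acts injectively on its special fiber. But $f_i$ acts locally nilpotently on $X^\vee$. Hence $\Hom(\W_\mu,X)=\Hom(X^\vee,\W_\mu^\vee)=0$.
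\end{proof}

\subsection{Exactness}

\begin{lemma}\label{lem:exact}
Let $X\in D^b(\cO^\Lambda)$.
\begin{enumerate}
\item[(a)] If $X$ lies in degrees $\geq0$, so does $\sF X$.
\item[(b)] If $\sF X$ lies in degrees $\leq0$, so does $X$.
\item[(c)] If $\sT^{-n}X$ lies in degrees $\leq0$ for all large $n$, so does $\sF X$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The complex $\RHom(M_\mu,\sF X)=\RHom(\W_\mu,X)$ lies in degrees $\geq0$ for all $\mu$. The lowest nonzero cohomology module of $\sF X$ has weights bounded above, so it contains a singular vector. Hence its degree is non-negative.

(b), (c) The $M_\mu$ form an exceptional collection for the dominance order, and therefore so do the $\W_\mu$. Thus $X$ has a finite filtration with quotients $X_\mu\otimes\W_\mu$, one for each $\mu$, where $X_\mu$ is a finite complex of vector spaces. Orthogonality gives, for large $n$,
\[\RHom(\sF X,M_\mu^\vee)\simeq X_\mu^*\simeq\RHom\big(\sT^{-n}X,\M(\widehat{\mu+n\eta})^\vee\big).\]
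Either hypothesis therefore puts all $X_\mu$ in degrees $\leq0$. Then $X$ and $\sF X$ lie in degrees $\leq0$.
\end{proof}

\begin{proposition}\label{prop:dualweyl}
For dominant $\lambda$, we have $\sF((\V^\lambda)^\vee)\simeq\oblv H_q^\lambda$.
\end{proposition}

\begin{proof}
Put $Y=\sF((\V^\lambda)^\vee)$. The algebra $\n_{t^{-n}}$ lies in $z^{-1}\g[z^{-1}]$, where $z$ is the loop variable. So $\V^\lambda$ is free over $U(\n_{t^{-n}})$. By Lemma~\ref{lem:free}, $\sT^{-n}(\V^\lambda)^\vee=(\sT_{t^{-n}}\V^\lambda)^\vee$ is a module. By Lemma~\ref{lem:exact}(a),(c), $Y$ is a module as well. Since $\W_\mu$ and $\M(\hat\mu)$ have the same class in $K_0$, Weyl's formula gives $\ch Y=\chi_\lambda$.

The singular vectors of weight $\mu$ in $Y$ form the space $\Hom(\W_\mu,(\V^\lambda)^\vee)$. It vanishes for non-dominant $\mu$ by Lemma~\ref{lem:nondom}. For dominant $\mu\neq\lambda$ it vanishes because $\W_\mu=\M(\hat\mu)$ and $(\V^\lambda)^\vee\subset\M(\hat\lambda)^\vee$. Hence the highest weight functional of $Y$ gives an embedding of $Y$ in $M_\lambda^\vee$, the graded dual of $U^+_\C$.

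The weight $\lambda-n\alpha_i$ does not occur in $Y$ for $n>\langle\lambda,\alpha_i^\vee\rangle$. So the image of $Y$ annihilates $J_\lambda$. By dimension it equals $J_\lambda^\perp$. The module $\oblv H_q^\lambda$ also has character $\chi_\lambda$ and singular vectors only in weight $\lambda$. By the same argument, it too is isomorphic to the submodule $J_\lambda^\perp$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:sph}}

Put $\sG=\sF^{-1}\circ\oblv$. Every $X\in\Rep_q(G)^\heartsuit$ has a finite right resolution by modules with flags of $H_q^\lambda$'s. By Proposition~\ref{prop:dualweyl}, $\sG X$ is a bounded complex in degrees $\geq0$ with cohomology in $\KL_\kappa(G)^\heartsuit$. By Lemma~\ref{lem:exact}(b) it also lies in degrees $\leq0$. So $\sG$ is an exact, fully faithful functor $\Rep_q(G)^\heartsuit\to\KL_\kappa(G)^\heartsuit$, and $\sG H_q^\lambda\simeq(\V^\lambda)^\vee$.

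The module $\sG V_q^\lambda$ has the same class in $K_0$ as $\V^\lambda$. By full faithfulness,
\[\Hom\big(\sG V_q^\lambda,(\V^\mu)^\vee\big)=\Hom(V_q^\lambda,H_q^\mu)=\C^{\delta_{\lambda\mu}}.\]
So $L(\hat\lambda)$ is its only simple quotient. Its highest weight vector gives a map $\V^\lambda\to\sG V_q^\lambda$ whose cokernel does not contain $L(\hat\lambda)$. This map is therefore surjective, and by characters it is an isomorphism.

Thus $\sG$ matches standard objects and costandard objects, and it induces an isomorphism on $\RHom$ from a standard object to a costandard one. Each of these two families generates the bounded derived category. So the derived functor of $\sG$ is an equivalence. It is $t$-exact, and hence $\sG$ is an equivalence. The relation $\sF\circ\oblv\circ\,\sG\simeq\oblv$ holds by construction. \qed

\end{document}
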